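\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tp}{Tp}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\sA}{\mathbb A}
\newcommand{\sB}{\mathbb B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\Proj}{\mathcal P}
\newcommand{\FF}{\mathbf F}

\title[Sliding into order]{Sliding into order: dichotomies for free amalgamation classes and guarded monotone SNP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mottet, Nagy and Pinsker confirmed the Bodirsky--Pinsker conjecture for first-order reducts of the random uniform hypergraphs and of their clique-free variants. We confirm it for all first-order reducts of all finitely bounded homogeneous structures with free amalgamation, in any finite relational signature. We also prove that every problem in guarded monotone SNP is in P or NP-complete, answering a question of Bienvenu, ten Cate, Lutz and Wolter. Both results follow from one dichotomy theorem, for Ramsey classes in which any embedding can be slid to any other in a bounded number of rounds. Every tractable case is solved by a single reduction to a finite-domain CSP.
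\end{abstract}

\maketitle

\section{Introduction}

Fix a class $\cK$ of finite relational structures and a finite set $\Psi$ of quantifier-free formulas. The problem $\mathrm{SAT}(\Psi,\cK)$ asks whether a given conjunction of substitution instances of formulas from $\Psi$ can be satisfied in a member of $\cK$. Bodirsky and Pinsker~\cite{BP} showed that this problem is in P or NP-complete when $\cK$ is the class of graphs. Bodirsky, Martin, Pinsker and Pongr\'acz~\cite{BMPP} treated the other amalgamation classes of graphs, and proposed free amalgamation classes as the next target. Mottet, Nagy and Pinsker~\cite{MNP} obtained the dichotomy for the class of all $\ell$-uniform hypergraphs and for the classes omitting a clique.

In these results a set of points of the relevant size is either an edge or a non-edge, so the finite algebra behind the problem has two elements. We remove every restriction on the signature.

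\begin{theorem}\label{thm:free}
Let $\cK$ be a finitely bounded free amalgamation class in a finite relational signature. Then every problem $\mathrm{SAT}(\Psi,\cK)$ is in $\mathrm P$ or $\mathrm{NP}$-complete.
\end{theorem}

The relations may be asymmetric, of different arities, and unary. For instance, the theorem covers directed graphs omitting finitely many tournaments, and hypergraphs with any number of vertex and edge colours.

Our second result concerns guarded monotone SNP (GMSNP). This logic expresses that the tuples of an input structure can be coloured so as to avoid finitely many patterns; see Section~\ref{sec:gmsnp} for the definition. Whether it has a complexity dichotomy was asked in~\cite{OBDA}.

\begin{theorem}\label{thm:gmsnp}
Every problem in $\mathrm{GMSNP}$ is in $\mathrm P$ or $\mathrm{NP}$-complete.
\end{theorem}

\subsection{The general theorem for constraint satisfaction problems}

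If $\cK$ is an amalgamation class with Fra\"iss\'e limit $\sB$, then $\mathrm{SAT}(\Psi,\cK)$ is the constraint satisfaction problem (CSP) of the first-order reduct of $\sB$ defined by $\Psi$. The Bodirsky--Pinsker conjecture~\cite{BPP}, in the form given in~\cite{BOP}, predicts the complexity of this CSP for every finitely bounded $\cK$. We prove it under a Ramsey assumption and the following geometric one.

Given maps $\varphi_0,\dots,\varphi_m$ on a set $V$, a number $t<m$ and a set $Y\subseteq V$, the \emph{hybrid} $\varphi_{t,Y}$ is the map equal to $\varphi_{t+1}$ on $Y$ and to $\varphi_t$ on $V\setminus Y$.

\begin{definition}\label{def:slide}
An amalgamation class $\cK$ with limit $\sB$ \emph{slides} if there is $m\geq1$ with the following property. Let $V\in\cK$ and $J\subseteq V$, and let $\varphi,\varphi'\colon V\to\sB$ be embeddings that agree on $J$. Then there are maps $\varphi=\varphi_0,\varphi_1,\dots,\varphi_m=\varphi'$, all agreeing on $J$, such that
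\begin{itemize}
\item every hybrid $\varphi_{t,Y}$ is an embedding of $V$ into $\sB$, and
\item the sets $\varphi_t(V\setminus J)$, $0<t<m$, are disjoint from each other and from $\varphi(V)\cup\varphi'(V)$.
\end{itemize}
\end{definition}

We write $\cK^<$ for the class of all members of $\cK$ with all possible linear orders, and $\Proj$ for the clone of projections on two elements.

\begin{theorem}\label{thm:main}
Let $\cK$ be a finitely bounded strong amalgamation class that slides and for which $\cK^<$ is Ramsey. Let $\sA$ be a first-order reduct, in a finite signature, of the Fra\"iss\'e limit of $\cK$.
\begin{enumerate}
\item If $\Pol(\sA)$ has no uniformly continuous minion homomorphism to $\Proj$, then $\CSP(\sA)$ is in $\mathrm P$.
\item Otherwise $\CSP(\sA)$ is $\mathrm{NP}$-complete.
\end{enumerate}
\end{theorem}

Free amalgamation classes satisfy these assumptions, and so do the templates of connected GMSNP sentences. Thus in both cases we obtain the conjectured algebraic criterion as well.

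\subsection{Related work}

Besides~\cite{BP,BMPP,MNP}, the known cases of Theorem~\ref{thm:free} include the reducts of unary structures~\cite{BM}. Theorem~\ref{thm:gmsnp} was known for the monadic fragment MMSNP (see~\cite{BMM}), for orientations avoiding tournaments~\cite{BG}, and for some edge-colouring problems~\cite{BMP}. The closest recent result is due to Barsukov, Feller, Hadek and Perinti~\cite{BFHP}, who prove the dichotomy for edge-colourings of graphs that avoid finitely many coloured cliques. Their cut-homotopies combine two colourings across a cut, and our hybrids play a similar role. The templates for GMSNP go back to~\cite{CSS,HN,BKS}; see also~\cite{BPR}.

\subsection{The methods}

As discovered in~\cite{MNP}, the useful polymorphisms may depend on a linear order that is absent from the problem. We handle this by letting the variables of a finite CSP range over \emph{formal terms} in ordered types. The equalities between variables are decided by this finite CSP, and the terms are evaluated only afterwards. Relaxations by formal terms come from the free structures of~\cite{BBKO}; see~\cite{BHZ} for the corresponding hierarchies. The new point is to perform the relaxation separately over each pattern of equalities.

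For hardness we lift a trivial finite algebra to the whole polymorphism clone. This is also the aim of mashups~\cite{BM}, the unique interpolation property~\cite{BB} and smooth approximations~\cite{MPsmooth}. We use two new ingredients. The first is that every polymorphism can be made idempotent on types, in an essentially unique way. The second is a way to find the points that have to be fixed by constants before the lifting can succeed. Our retractions follow the idea of~\cite{MPcores}.

\subsection{What remains open}

We do not prove the full conjecture. For example, linear orders do not slide: on a chain $v_0<\dots<v_m$, the hybrids force $\varphi_m(v_0)<\varphi_0(v_m)$. The most general theorem of~\cite{MNP} concerns Ramsey classes of hypergraphs with a primitivity condition. We do not know whether all of these slide, although the two families treated explicitly there do. We also do not address the decidability of the criterion, which~\cite{MNP} establishes for hypergraphs.

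\subsection{Organisation}

Section~\ref{sec:prelim} sets up the notation and Section~\ref{sec:algo} gives the algorithm. Section~\ref{sec:overview} reduces Theorem~\ref{thm:main} to two hardness statements, which are proved in Sections~\ref{sec:shapes} and~\ref{sec:hard}. Section~\ref{sec:apps} derives Theorems~\ref{thm:free} and~\ref{thm:gmsnp}.

\section{Preliminaries}\label{sec:prelim}

Until Section~\ref{sec:apps} we fix $\cK$, $m$ and $\sA$ as in Theorem~\ref{thm:main}. Let $(\sB,<)$ be the Fra\"iss\'e limit of $\cK^<$, with domain $B$; then $\sB$ is the limit of $\cK$. Finite boundedness means that a finite structure is in $\cK$ once all its substructures up to some fixed size are. Fix $k\geq3$ which is at least this size and at least the arities of all relations of $\sA$ and $\sB$. A \emph{type} is an orbit of tuples under $\Aut(\sB)$, and an \emph{ordered type} is an orbit under $\Aut(\sB,<)$. For single points the two notions coincide, and we regard $1$-types as subsets of $B$.

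\subsection{Polymorphisms and finite algebras}

For an $n$-ary operation $f$ and $\pi\colon[n]\to[r]$, put $f^\pi(x_1,\dots,x_r)=f(x_{\pi(1)},\dots,x_{\pi(n)})$. A minion homomorphism to $\Proj$ assigns to each $n$-ary $f$ an index $\xi(f)\in[n]$ such that $\xi(f^\pi)=\pi(\xi(f))$. It is uniformly continuous if, for each $n$, the index depends only on the restriction of $f$ to a fixed finite set. An operation is \emph{cyclic} if it is invariant under cyclic shifts of its arguments.

A \emph{naked set} of a clone is an invariant set $S$ with an invariant equivalence relation $\sim$ that has two classes, on which every operation acts as a projection. The coordinate of this projection is the \emph{index} of the operation. We use the following results.

\begin{itemize}
\item[(F1)] $\CSP(\sA)$ is in NP. It is NP-hard if $\Pol(\sA)$ has a uniformly continuous minion homomorphism to $\Proj$~\cite{BOP}.
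\item[(F2)] The CSP of a finite structure with a cyclic polymorphism of arity at least $3$ is in P~\cite{Bulatov,Zhuk}.
\item[(F3)] An idempotent clone on a finite set $D$ without a naked set contains a cyclic operation of every prime arity $p>|D|$~\cite{BJ,BK}.
\end{itemize}

We also need a simple observation. Let $(S,\sim)$ be an inclusion-minimal naked set of an idempotent clone, and let $h$ be a homomorphism onto an action with no naked set. Then
\begin{equation}\label{eq:fibre}
h\text{ is constant on }S.
\end{equation}
Indeed, some fibre of $h$ meets both classes, since otherwise $h(S)$ would be naked. This fibre is invariant, so it contains $S$ by minimality.

\subsection{Canonical functions and shapes}

Functions $B^n\to B$ are \emph{jointly canonical} if, when they are applied to tuples $\bar a_1,\dots,\bar a_n$, the ordered type of the concatenated results depends only on the ordered types of the $\bar a_i$. A single such function is \emph{canonical}.

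The Ramsey property passes to products and to expansions by finitely many constants~\cite{BPT}, and to superpositions of strong amalgamation classes in disjoint signatures~\cite{BodRamsey}. In particular, a fixed number of functions on $W^n$, for large enough finite $W\subseteq B$, are jointly canonical on a product of ordered copies of any prescribed finite set. By compactness, every polymorphism $f$ \emph{interpolates} a canonical polymorphism $g$: on each finite set, $g$ agrees with some $\beta f(\alpha_1x_1,\dots,\alpha_nx_n)$, where $\beta,\alpha_i\in\Aut(\sB,<)$.

The \emph{shape} of a tuple consists of the $1$-types of its entries and the equalities between them. Let $\Sh$ be the finite set of shapes of pairs.

\begin{lemma}\label{lem:shape}
Canonical functions act on shapes. A unary canonical function is injective or constant on each $1$-type.
\end{lemma}

\begin{proof}
Let $f$ be canonical, and suppose that $f(\bar a)=f(\bar b)$ and $a_i\neq b_i$. We claim that $f$ ignores its $i$th argument on the product of the $1$-types of $\bar b$.

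By strong amalgamation there is $b'\neq b_i$ with the same ordered type over $a_i$. Replacing $b_i$ by $b'$ does not change $f(\bar b)$. Write $\{b_i,b'\}=\{u,v\}$ with $u<v$. By canonicity, on this product $f$ is unchanged when the $i$th argument moves along any pair with the ordered type of $(u,v)$. If $(x,w)$ and $(x',w)$ both have the type of $(u,v)$, then $w$ can be chosen above $x$ and $x'$, so $x$ may be exchanged for $x'$. Sliding the structure $\{u,v\}$ joins any two points of this $1$-type by $m$ such exchanges. This proves the claim, and the same holds for $\bar a$.

So the equality $f(\bar a)=f(\bar b)$ survives any change of the pairs $(a_i,b_i)$ with $a_i\neq b_i$ within their $1$-types. For the other pairs, the shape determines the ordered type. Both statements follow.
\end{proof}

\subsection{Two retractions}

Write $\bar a\equiv\bar b$ if endomorphisms of $\sA$ map $\bar a$ to $\bar b$ and $\bar b$ to $\bar a$. Call $\bar a$ \emph{maximal} if $u(\bar a)\equiv\bar a$ for every endomorphism $u$. If $\bar a$ is maximal and $\bar a_i\equiv\bar a$ for all $i$, then
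\begin{equation}\label{eq:max}
f(\bar a_1,\dots,\bar a_n)\equiv\bar a\quad\text{for all }f\in\Pol(\sA),
\end{equation}
since the left side is an endomorphic image of $\bar a$.

By~\cite{BodCores}, $\sA$ is homomorphically equivalent to a structure whose endomorphisms agree with automorphisms on all finite sets. An endomorphism of $\sA$ that factors through this structure has only maximal tuples in its range. So does any canonical endomorphism $e_1$ that it interpolates. Let $e_0$ be a canonical endomorphism with the smallest possible image on $\Sh$. Let $e$ be a power of $e_1e_0$ that is idempotent on $\Sh$, and put $\Sh'=e(\Sh)$. All tuples in $e(B)$ are maximal, and $eu$ permutes $\Sh'$ for every canonical endomorphism $u$.

Let $\Theta$ be the set of $1$-types meeting $e(B)$; each of them is preserved by $e$. Let $\Theta_\infty$ consist of those on which $e$ is injective, and let $C$ be the set of points of $e(B)$ in the remaining ones. Idempotence on $\Sh$ shows that $C$ has exactly one point in each remaining $1$-type, and that $e$ maps the whole $1$-type to this point. Consequently $e$ fixes $C$ pointwise, and the type of $e(\bar a)$ \emph{over $C$} depends only on the ordered type of $\bar a$.

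For a finite set $U$, let $\Tp(U)$ be the set of types over $C$ of injective maps $U\to\bigcup\Theta_\infty$. By the choice of $k$, its elements correspond to the compatible families of types on the subsets of $U$ of size at most $k$. A \emph{constraint on $U$} is an atomic formula of $\sA$ with arguments in $U\cup C$. An operation on types \emph{preserves constraints} if its value satisfies every constraint that all its arguments satisfy.

Consider the families of maps $\eta_U\colon\Tp(U)\to\Tp(U)$, indexed by the finite linearly ordered sets $U$, that preserve constraints and commute with restrictions and with order isomorphisms. They form a finite monoid $\mathcal E$. Applying $e$ to an order-preserving realisation of a type defines an element $\bar e\in\mathcal E$. Let $\eta_0$ be a product of all elements of $\mathcal E$, let $\varepsilon$ be an idempotent power of $\bar e\eta_0$, and let
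\[Q(U)=\varepsilon_U(\Tp(U)).\]
Note that $Q(U)$ depends on the order of $U$. These sets have three properties.
\begin{itemize}
\item[(Q1)] A tuple realising a type in $Q(U)$, together with $C$, is maximal.
\item[(Q2)] No element of $\mathcal E$ has an image on $\Tp(U)$ smaller than $Q(U)$.
\item[(Q3)] Types in $Q(U)$ and $Q(U')$ that agree on $U\cap U'$ have a common extension in $Q(U\cup U')$, for any order on the union extending the given ones.
\end{itemize}
For (Q3), amalgamate strongly and apply $\varepsilon$. For an infinite ordered set $V$, we let $Q(V)$ be the compact space of compatible families $(y|_U\in Q(U))_{U\subseteq V\text{ finite}}$.

Finally, let $X$ be a finite ordered set, and let $\lambda$ choose an element of $Q(\{x\})$ for each $x\in X$. For $U\subseteq X$, let $Q_\lambda(U)$ consist of the types in $Q(U)$ that agree with $\lambda$ on singletons. Let $L(X,\lambda)$ be the clone of idempotent operations $f$ on $Q_\lambda(X)$ that preserve constraints and are \emph{local}: for every $U\subseteq X$, the type $f(y_1,\dots,y_n)|_U$ depends only on $y_1|_U,\dots,y_n|_U$. By (Q3), this clone acts on each $Q_\lambda(U)$.

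\section{A Polynomial-Time Algorithm From Formal Terms}\label{sec:algo}

Fix $N\geq|\Sh|$ such that $|\Tp(U)|\leq N$ whenever $|U|\leq2k$, and fix an odd prime $p>N$.

\begin{theorem}\label{thm:algo}
Suppose that
\begin{itemize}
\item[(S)] some $p$-ary canonical polymorphism $f$ of $\sA$ is cyclic on shapes, and
\item[(L)] every clone $L(X,\lambda)$ contains a cyclic operation of arity $p$.
\end{itemize}
Then $\CSP(\sA)$ is in $\mathrm P$.
\end{theorem}

\begin{proof}
\emph{Formal terms.} Let $\mathcal V$ be the variety generated by all algebras with at most $N$ elements and a single $p$-ary cyclic operation $c$. Its free algebra $\FF(Y)$ over a finite set $Y$ is finite. A map $r\colon Y\to Y'$ induces a homomorphism $r_*\colon\FF(Y)\to\FF(Y')$. For $t\in\FF(Y)$ and a map $g$ from $Y$ to an algebra in $\mathcal V$, let $t[g]$ be the value of $t$ under $g$. For $t_i\in\FF(Y_i)$, define
\[t_1\otimes\dots\otimes t_p=t_1[y_1\mapsto t_2[y_2\mapsto\cdots t_p[y_p\mapsto(y_1,\dots,y_p)]\cdots]]\in\FF(Y_1\times\dots\times Y_p).\]
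This product commutes with maps $Y_i\to Y_i'$.

Let $Y$ be a set of ordered types of tuples of a fixed length, closed under $f$. Let $Y_\sigma$ be the set of its members of shape $\sigma$, and put
\[D(Y)=\{(\sigma,t): Y_\sigma\neq\emptyset,\ t\in\FF(Y_\sigma)\}.\]
By Lemma~\ref{lem:shape}, we can define an operation on $D(Y)$ by
\[\tilde f\big((\sigma_1,t_1),\dots,(\sigma_p,t_p)\big)=\big(f(\sigma_1,\dots,\sigma_p),\ f_*(t_1\otimes\dots\otimes t_p)\big).\]
By (S), the values of $\tilde f$ on the $p$ cyclic shifts of a tuple $\bar d$ all have the same shape. We may therefore apply $c$ to their second components; call the result $g(\bar d)$. The operation $g$ is cyclic because $c$ is. If restriction to a subtuple maps $Y$ into $Y'$, then the induced map $D(Y)\to D(Y')$ commutes with $g$.

Form a finite structure on the disjoint union of the sets $D(Y)$, for tuples of length at most $2k$. Its relations are these sets and the graphs of the restriction maps. Extend $g$ by a constant on tuples that mix different sets. It is then a cyclic polymorphism, so the CSP of this structure is in P by (F2).

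\emph{The reduction.} Take an instance of $\CSP(\sA)$ with variable set $V$. For non-empty $U\subseteq V$ with $|U|\leq2k$, let $Y_U$ be the set of ordered types of maps $U\to B$ that satisfy all constraints of the instance lying within $U$. Reject if some $Y_U$ is empty. Otherwise, accept if and only if there are elements $(\sigma_U,t_U)\in D(Y_U)$ that are compatible with all restrictions. This is an instance of polynomial size of the finite CSP above. A solution of the original instance gives such elements, with each $t_U$ a generator.

\emph{Soundness.} Suppose that the algorithm accepts. The shapes $e(\sigma_U)$ are compatible. Since $k\geq3$, they define an equivalence relation on $V$ and a $1$-type in $\Theta$ for each class. Send each class whose $1$-type is not in $\Theta_\infty$ to the corresponding point of $C$. Let $X$ be the set of the other classes, ordered arbitrarily, and let $\hat U\subseteq X$ consist of those that meet $U$.

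For $y\in Y_U$ of shape $\sigma_U$, the type of $e(y)$ over $C$ is an element of $\Tp(\hat U)$. Let $\mu_U(y)$ be its image under $\varepsilon$. The maps $\mu_U$ commute with restrictions. On a single variable they depend only on the shape, so there is one $\lambda$ such that every $\mu_U$ takes values in $Q_\lambda(\hat U)$.

The operation given by (L) makes each $Q_\lambda(\hat U)$ an algebra in $\mathcal V$, and restrictions are homomorphisms. Hence the types
\[q_U=t_U[\mu_U]\in Q_\lambda(\hat U)\]
are compatible with restrictions. If $|U|,|U'|\leq k$ and $\hat U=\hat U'$, then $q_U=q_{U\cup U'}=q_{U'}$. So the $q_U$ combine to an element of $\Tp(X)$. It satisfies every constraint of the instance, because $e$, $\varepsilon$ and the operation from (L) preserve constraints.
\end{proof}

\section{Overview of the proof of Theorem~\ref{thm:main}}\label{sec:overview}

By (F1) and Theorem~\ref{thm:algo}, it suffices to prove two propositions.

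\begin{proposition}\label{prop:S}
If {\rm(S)} fails, then $\Pol(\sA)$ has a uniformly continuous minion homomorphism to $\Proj$.
\end{proposition}

\begin{proposition}\label{prop:L}
If {\rm(L)} fails, then $\Pol(\sA)$ has a uniformly continuous minion homomorphism to $\Proj$.
\end{proposition}

In both cases the failure gives a naked set. An arbitrary polymorphism is canonical on suitable regions of its domain, and each region gives it an index. We must show that the index does not depend on the region. To do so, we slide one region to another and follow the index along the hybrids.

For shapes this can be done directly. For (L), moving certain points may really change the index. We call these points sensitive and keep them fixed. A new difficulty then appears: the behaviour of a polymorphism away from the fixed points may depend on types over these points. Idempotence removes this dependence, so we first show how to make polymorphisms idempotent on types.

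\section{Injectivity and the Action on Shapes}\label{sec:shapes}

\subsection{Polymorphisms keep points apart}

The following lemma is needed in Section~\ref{sec:hard}.

\begin{lemma}\label{lem:neq}
Let $\theta_1,\theta_2\in\Theta_\infty$, and let $(u_i,v_i)\in\theta_1\times\theta_2$, $i\in[n]$, be maximal pairs with $u_i\neq v_i$. Then $f(u_1,\dots,u_n)\neq f(v_1,\dots,v_n)$ for every $n$-ary $f\in\Pol(\sA)$.
\end{lemma}

\begin{proof}
Let $D$ be the set of types of these pairs. Write $[a,z]$ for the $\equiv$-class of $(e(a),e(z))$. Call a pair $(q,q')$ of distinct classes \emph{good} if each type in $D$ has a realisation $(u,v)$ with $[u,z]=q$ and $[v,z]=q'$ for some $z$.

It suffices to find a good pair. Indeed, by maximality an endomorphism maps $(e(u),e(v))$ to $(u_i,v_i)$. This yields $z_i$ with $(u_i,z_i)\in q$ and $(v_i,z_i)\in q'$. By~\eqref{eq:max}, the pairs $(f(\bar u),f(\bar z))$ and $(f(\bar v),f(\bar z))$ lie in different classes.

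Suppose that no pair is good. By strong amalgamation, $\sB$ contains a finite tree of depth $m$ with the following properties. Its root $z$ is in $\theta_1$, and its levels alternate between $\theta_1$ and $\theta_2$. For each type in $D$, every inner node has a child with which it forms a pair of that type, in the appropriate direction. Let $\varphi_0$ be the inclusion of the tree. By the Ramsey property there is an embedding $\varphi_m$ of the tree, avoiding $z$, on whose range $[\,\cdot\,,z]$ depends only on the $1$-type. The values on $\theta_1$ and $\theta_2$ coincide, since otherwise they form a good pair. Call this value $q$. We have $q\neq[z,z]$, because $e$ is injective on $\theta_1$.

Slide $\varphi_0$ to $\varphi_m$. We find nodes $a_t$ of depth $t$ with $[\varphi_t(a_t),z]\neq q$, starting from the root. Given $a_t$, put $q'=[\varphi_t(a_t),z]$. Neither $(q',q)$ nor $(q,q')$ is good. Hence $a_t$ has a child $a_{t+1}$ such that $[b,z]\neq q$ whenever $(\varphi_t(a_t),b)$ has the type of $(a_t,a_{t+1})$. Since hybrids are embeddings, this applies to $b=\varphi_{t+1}(a_{t+1})$. For $t=m$ we contradict the choice of $\varphi_m$.
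\end{proof}

\subsection{Proof of Proposition~\ref{prop:S}}

Canonical polymorphisms that preserve $\Sh'$ and are idempotent on it induce a clone on $\Sh'$. If this clone had no naked set, (F3) and precomposition with $e$ would give (S). So it has one, and by~\eqref{eq:fibre} there is a naked set of one of two kinds:
\begin{itemize}
\item[(a)] a naked set for the action on $\Theta$;
\item[(b)] the two shapes $=$ and $\neq$ of pairs from one $1$-type $\theta$.
\end{itemize}

For a canonical polymorphism $g$, let $\nu_g$ be the permutation of $\Sh'$ induced by $x\mapsto eg(x,\dots,x)$. It is determined by the permutation of $\Theta$ that it induces, and its inverse is one of its powers. The operation $\nu_g^{-1}eg$ on $\Sh'$ thus belongs to our clone. Let $\iota(g)$ be its index. Then $\iota(g^\pi)=\pi(\iota(g))$.

Call jointly canonical $r$-ary polymorphisms $g,g'$ \emph{mixable} if there is $j\in[r]$ such that, for every $Y\subseteq B$, the function
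\[g_Y(\bar x)=\begin{cases}g'(\bar x)&\text{if }x_j\in Y,\\ g(\bar x)&\text{otherwise}\end{cases}\]
is a polymorphism.

\medskip\noindent\emph{Claim 1. Mixable polymorphisms satisfy $\iota(g)=\iota(g')$.}

If $Y$ is a union of $1$-types, then $g_Y$ is canonical. Add the $1$-types to $Y$ one at a time. Two consecutive functions agree unless $x_j$ lies in the $1$-type being added. Their permutations of $\Theta$ then agree on all but at most one element, so they are equal. In case (a), their indices are equal too, because two different projections can be distinguished with the class of $x_j$ prescribed. This settles case (a).

In case (b) we have shown $\nu_g=\nu_{g'}$. After composing both functions with one canonical endomorphism, we may assume that they are idempotent on $\Sh'$. Put $l=\iota(g)$ and $l'=\iota(g')$. On $\theta^r$, the function $g$ is an injective function of $x_l$ with values in $\theta$, and $g'$ is one of $x_{l'}$. Suppose that $l\neq l'$; by symmetry we may assume $l'\neq j$. For $\bar x,\bar x'\in\theta^r$,
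\begin{equation}\label{eq:mixed}
x_l\neq x_l'\ \Longrightarrow\ g'(\bar x)\neq g(\bar x').
\end{equation}
Otherwise, replace $x'_l$ by a different point with the same ordered type over $x_l$. By joint canonicity this does not change $g(\bar x')$, contradicting injectivity.

Let $s$ be a binary polymorphism with $s(\theta^2)\subseteq\theta$, and suppose that $s(a)=s(b)$ for distinct $a,b\in\theta^2$. Choose a projection $s_0$ with $s_0(a)\neq s_0(b)$, and put $Y=\{s(a)\}$. Substitute $s_0$ in position $l'$ of $g_Y$, and $s$ in all other positions. The resulting polymorphism maps $\theta^2$ into $\theta$ and separates $a$ from $b$. By~\eqref{eq:mixed}, it also separates all pairs in $\theta^2$ that $s$ separates. By induction, compactness and interpolation, some canonical binary polymorphism maps $\theta^2$ injectively into $\theta$. This contradicts the nakedness of $\{=,\neq\}$.

\medskip\noindent\emph{Claim 2. For each $\pi\colon[n]\to[r]$ there is a finite $W\subseteq B$ with the following property. Let $f\in\Pol(\sA)$ be $n$-ary, and consider two functions on $W^r$ of the form}
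\[\bar x\mapsto f\big(\varphi_1(x_{\pi(1)}),\dots,\varphi_n(x_{\pi(n)})\big),\qquad \varphi_i\colon W\to\sB\text{ embeddings}.\]
\emph{If they act on shapes like canonical polymorphisms $g$ and $g'$, then $\iota(g)=\iota(g')$.}

There are finitely many $r$-ary actions on shapes. So if the claim fails, one pair $g,g'$ with different indices occurs for arbitrarily large $W$. For each such $W$, slide the $n$ embeddings one after another. This gives $nm+1$ functions on $W^r$. The hybrids show that all mixtures of two consecutive functions, along the relevant coordinate $\pi(i)$, preserve the relations of $\sA$. The Ramsey property and compactness now give jointly canonical polymorphisms $g_0,\dots,g_{nm}$, with consecutive ones mixable, such that $g_0$ and $g_{nm}$ act on shapes like $g$ and $g'$. This contradicts Claim 1.

\medskip
Put $\xi(f)=\iota(g)$, where $g$ is a canonical polymorphism interpolated by $f$. By Claim 2 with $\pi=\mathrm{id}$, this is well defined and locally constant. It is invariant under left composition with $\Aut(\sB,<)$, and the $n$-ary polymorphisms modulo this action form a compact space. Hence $\xi$ is uniformly continuous. If $f^\pi$ interpolates $g'$, then Claim 2 applies to $g'$ and $g^\pi$, and gives $\xi(f^\pi)=\pi(\xi(f))$. \qed

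\section{The Hard Case for Injective Types}\label{sec:hard}

This section proves Proposition~\ref{prop:L}. We may assume that $\Theta_\infty\neq\emptyset$, since otherwise (L) holds trivially.

\subsection{Local permutations}

A \emph{local map} on an ordered set $V$ is a family of maps $\delta_U\colon Q(U)\to Q(U)$, for finite $U\subseteq V$, that preserve constraints and commute with restrictions. Unlike the elements of $\mathcal E$, it need not commute with order isomorphisms.

\begin{lemma}\label{lem:perm}
If a local map $\delta$ on a finite ordered set $U$ extends to every finite ordered set containing $U$, then $\delta_U$ is a permutation.
\end{lemma}

\begin{proof}
Suppose not, and let $V$ be a finite ordered set. For each $U'\subseteq V$ of size $|U|$, there is a local map on $V$ that is not injective on $Q(U')$. The composition of these maps is injective on no such $Q(U')$. Colour the subsets of $V$ of size at most $\max(k,|U|)$ by the maps that this composition induces on them. Let $V$ grow, and apply Ramsey's theorem. We obtain a family that commutes with order isomorphisms and is not injective on $Q(U)$. Precomposed with $\varepsilon$, it contradicts (Q2).
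\end{proof}

Let $\chi\colon U\to U'$ be any bijection of finite ordered sets. Define the \emph{transport}
\[\chi_*\colon Q(U)\to Q(U'),\qquad \chi_*(y)=\varepsilon(y\circ\chi^{-1}).\]
Lemma~\ref{lem:perm} applies to $(\chi^{-1})_*\chi_*$ and to $\chi_*(\chi^{-1})_*$. So $\chi_*$ is a bijection. Its inverse $\chi^*$ is $(\chi^{-1})_*$ followed by a power of $(\chi^{-1})_*\chi_*$, so it too preserves constraints and commutes with restrictions. Along any injection $\chi\colon V\to V'$ we can thus pull back a type $s$ to $\chi^*s$, and a local map $\delta$ to $\chi^*\circ\delta\circ\chi_*$. On a subset $U$, the pull-back depends only on $\chi|_U$. If $\chi$ preserves the order, it is a mere relabelling.

Now let $V$ be a countable dense order without endpoints. By Lemma~\ref{lem:perm}, the local maps on $V$ form a compact group $\Gamma$. For finite $J\subseteq V$, let
\[\Gamma_J=\{\delta\in\Gamma:\delta_U=\mathrm{id}\text{ for all }U\not\supseteq J\}.\]
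Thus $\Gamma_\emptyset=\Gamma$, and $\Gamma_J$ is trivial for $|J|>k$.

\begin{lemma}\label{lem:cube}
Let $\delta\in\Gamma_J$.
\begin{enumerate}
\item $\delta_J=\mathrm{id}$.
\item Fix a finite $D\subseteq V\setminus J$. Let $T\supsetneq J$ be disjoint from $D$, with $|T\setminus J|=|D|$. Then $\delta_T$ is determined, by a rule independent of $T$, by the order type of $T$ over $J$ and by the following data for the sets $U$ with $J\subseteq U\subsetneq T$: the order on $U\cup D$, and the maps $\delta_{U\cup D'}$ for $D'\subseteq D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $\delta_J(a)\neq a$. On sets containing $J$, apply $\delta$ to the types that restrict to $a$ on $J$, and fix all other types. On the other sets, use the identity. This is a local map. It identifies $a$ and $\delta_J(a)$, contradicting Lemma~\ref{lem:perm}.

(2) List $T\setminus J$ as $t_1<\dots<t_r$ and $D$ as $d_1<\dots<d_r$. For $R\subseteq[r]$, let $\delta^R$ be the pull-back of $\delta$ along the map $V\setminus D\to V$ that replaces $t_i$ by $d_i$ for all $i\in R$ and fixes all other points. Define local maps on $V\setminus D$ by
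\[\omega_0(R)=\delta^R,\qquad \omega_i(R)=\omega_{i-1}(R)\,\omega_{i-1}(R\cup\{i\})^{-1}\quad(R\subseteq\{i+1,\dots,r\}).\]
The two maps $\omega_{i-1}(R)$ and $\omega_{i-1}(R\cup\{i\})$ agree on sets that omit $t_i$. By induction, $\omega_i(R)$ is the identity on all sets not containing $J\cup\{t_1,\dots,t_i\}$. By (1), $\omega_r(\emptyset)$ is the identity on $T$. It is a group word in which $\delta^\emptyset$ occurs exactly once. Solving for this occurrence expresses $\delta_T$ by the maps $\delta^R_T$ with $R\neq\emptyset$, and these are determined by the listed data.
\end{proof}

\subsection{The generic input}

An \emph{$n$-input} is an ordered set $V$ with types $y_1,\dots,y_n\in Q(V)$ that agree on every singleton. By (Q3), the finite $n$-inputs form a strong amalgamation class. Let $P=P_n$ be its Fra\"iss\'e limit. Its order is dense and has no endpoints, and from now on $\Gamma$ refers to $P$. Embeddings and copies are always those of $n$-inputs, so they preserve the order.

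A finite $U\subseteq P$ is \emph{diagonal} if $y_1|_U=\dots=y_n|_U$. A \emph{solution} is a type $s\in Q(P)$ that satisfies every constraint satisfied by all $y_i$. The solutions form a compact space on which $\Gamma$ acts. A solution is \emph{idempotent} if $s|_U=y_1|_U$ for all diagonal $U$. It is \emph{idempotent off $J$} if this holds for all diagonal $U\not\supseteq J$.

A colouring of finite subsets is \emph{$J$-canonical on $W\supseteq J$} if, for $J\subseteq U\subseteq W$, the colour of $U$ depends only on the isomorphism type of the input $U$ over $J$. We regard a solution $s$ as the colouring $U\mapsto s|_U$, and a local map $\delta$ as $U\mapsto\delta_U$, identifying $U$ with $[|U|]$ in increasing order.

\begin{lemma}\label{lem:ramsey}
For finite $J\subseteq W\subseteq P$ and any number of colours, there is a finite $W^+\supseteq W$ such that every colouring of the subsets of $W^+$ of size at most $|W|$ is $J$-canonical on some copy of $W$ over $J$.
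\end{lemma}

\begin{proof}
Let $\Omega$ be the limit of the superposition of $n$ copies of $\cK^<$. Fix in $\Omega$ a copy of $C\cup J$, with the type $y_i|_J$ in coordinate $i$, with all $n$ orders equal, and with $C$ placed first. With these points as constants, $\Omega$ is Ramsey. Take the points whose $n$ types over $C$ coincide and belong to $Q$, order them by the first order, and apply $\varepsilon$ in every coordinate. The result is an $n$-input, so it embeds into $P$ over $J$.

Pull a given colouring of $P$ back to $\Omega$. It is canonical on a copy of $W$ with all $n$ orders equal. Since $\varepsilon$ fixes this copy, its image is the required copy in $P$. Compactness gives $W^+$.
\end{proof}

By strong amalgamation, such a copy can be chosen to avoid any finite set disjoint from $J$.

\begin{lemma}\label{lem:slideP}
Let $J\subseteq W\subseteq P$ be finite, and let $\varphi,\varphi'\colon W\to P$ be embeddings that fix $J$. There are maps $\varphi=\varphi_0,\dots,\varphi_m=\varphi'$ fixing $J$ such that every hybrid $\chi$ is injective and satisfies $\chi_*(y_i|_W)=y_i|_{\chi(W)}$ for all $i$.
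\end{lemma}

\begin{proof}
Let $Z$ consist of $\varphi(W)\cup\varphi'(W)$ and $m-1$ new disjoint copies of $W\setminus J$. For each $i$, realise $y_i$ on $\varphi(W)\cup\varphi'(W)$ in $\sB$, and slide with $J\cup C$ fixed. This gives a type in $\Tp(Z)$ for which all hybrids are embeddings of $y_i|_W$. Extend the order to $Z$ arbitrarily, and apply $\varepsilon$ to these $n$ types. We obtain an $n$-input extending $\varphi(W)\cup\varphi'(W)$. Embed it into $P$ over this set. The required equalities hold by the definition of transport.
\end{proof}

A \emph{$J$-path} is a family $(s_{t,Y})$, for $t<m$ and $Y\subseteq P\setminus J$, of solutions or of local maps, such that
\begin{itemize}
\item the restriction of $s_{t,Y}$ to $U$ depends only on $t$ and $Y\cap U$, and
\item $s_{t,P\setminus J}=s_{t+1,\emptyset}$ for $t<m-1$.
\end{itemize}
It leads from $s_{0,\emptyset}$ to $s_{m-1,P\setminus J}$. We use paths through the following principle. Suppose that a closed property holds at the start of a path, and passes from $s_{t,Y}$ to $s_{t,Y\cup\{w\}}$ for all $t,Y,w$. Then it holds at the end. Indeed, we can add the points of $P\setminus J$ one at a time and pass to the limit, for each $t$ in turn.

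\begin{lemma}\label{lem:path}
Let $s$ be a solution or a local map on $P$, and let $J$ be finite. There is a $J$-path from a $J$-canonical object to $s$. On each finite set, each of its members is a pull-back of $s$ along an injection that fixes $J$ and transports the input to the input.
\end{lemma}

\begin{proof}
For finite $W\supseteq J$, Lemma~\ref{lem:ramsey} gives an embedding $\varphi$ of $W$ over $J$ on whose range $s$ is $J$-canonical. Apply Lemma~\ref{lem:slideP} to $\varphi$ and the inclusion of $W$, and pull $s$ back along the hybrids. Pull-backs of solutions are solutions, since transport preserves constraints in both directions. Now let $W$ exhaust $P$. Along a subsequence, the value for each $t$, each finite $U$ and each $Y\cap U$ is eventually constant. The limits form the path.
\end{proof}

\subsection{Making solutions idempotent}

\begin{proposition}\label{prop:exist}
If a solution $s$ is idempotent off $J$, then $\delta s$ is idempotent for some $\delta\in\Gamma_J$. In particular, every solution can be made idempotent by an element of $\Gamma$.
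\end{proposition}

\begin{proof}
We use downward induction on $|J|$. If $|J|>k$, or if $J$ is not diagonal, then $s$ is already idempotent. Otherwise, take the path of Lemma~\ref{lem:path}. All its members are idempotent off $J$. Call a solution \emph{correctable} if an element of $\Gamma_J$ makes it idempotent. This property is closed, because $\Gamma_J$ is compact.

We first show that $s_{0,\emptyset}$ is correctable. Let $U\supseteq J$, and let $a\in Q(U)$ agree with the input on $J$. Embed the input $(U;a,\dots,a)$ into $P$ over $J$, and let $\eta_U(a)$ be the type that $s_{0,\emptyset}$ gives to the copy. This is well defined by canonicity. In all other cases put $\eta_U(a)=a$. Since $s_{0,\emptyset}$ is a solution and is idempotent off $J$, this defines an element $\eta\in\Gamma_J$. By construction, $\eta^{-1}s_{0,\emptyset}$ is idempotent.

Next, suppose that $\delta s_{t,Y}$ is idempotent, where $\delta\in\Gamma_J$, and let $w\notin J$. The solution $\delta s_{t,Y\cup\{w\}}$ is idempotent off $J$, and it agrees with $\delta s_{t,Y}$ on all sets omitting $w$. So it is idempotent off $J\cup\{w\}$. By induction, an element of $\Gamma_{J\cup\{w\}}\subseteq\Gamma_J$ makes it idempotent. The path principle now shows that $s$ is correctable.
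\end{proof}

Say that $\delta\in\Gamma$ \emph{fixes the diagonal} if $\delta_U(y_1|_U)=y_1|_U$ for all diagonal $U$.

\begin{proposition}\label{prop:unique}
Let $\delta\in\Gamma$ fix the diagonal. Let $T\subseteq P$ be finite, and let $a\in Q(T)$ agree with every $y_i$ on every proper subset of $T$. Then $\delta_T(a)=a$.
\end{proposition}

\begin{proof}
The elements of $\Gamma$ that fix all such $a$, for all $T$, form a closed subgroup $\Pi$. We show by downward induction on $|J|$ that every $\delta\in\Gamma_J$ which fixes the diagonal lies in $\Pi$. This is trivial for $|J|>k$.

Suppose first that $\delta$ is $J$-canonical. By Lemma~\ref{lem:cube}(1), we need only consider $T\supsetneq J$. Let $T^\circ\subseteq P$ be a copy over $J$ of the input $(T;a,\dots,a)$. Corresponding proper subsets of $T$ and $T^\circ$ that contain $J$ are isomorphic over $J$. Fix $D$ as in Lemma~\ref{lem:cube}(2), and colour each $U\supseteq J$ by the data listed there. Choose a copy of $T\cup T^\circ$ over $J$, avoiding $D$, on which this colouring is $J$-canonical. By Lemma~\ref{lem:cube}(2), $\delta$ induces the same map on the copies of $T$ and $T^\circ$. As $\delta$ is $J$-canonical, $\delta_T=\delta_{T^\circ}$. The latter map fixes $a$, because $T^\circ$ is diagonal. Thus $\delta\in\Pi$.

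In general, take the path $(\delta_{t,Y})$ of Lemma~\ref{lem:path}. Its members lie in $\Gamma_J$ and fix the diagonal, so its start is in $\Pi$. Each quotient $\delta_{t,Y}^{-1}\delta_{t,Y\cup\{w\}}$ lies in $\Gamma_{J\cup\{w\}}$ and fixes the diagonal, so it is in $\Pi$ by induction. The path principle gives $\delta\in\Pi$.
\end{proof}

\subsection{A naked set and its sensitive points}

Assume from now on that (L) fails for $L=L(X,\lambda)$. Then the action of $L$ on some $Q_\lambda(T)$ has a naked set. Otherwise, (F3) gives for each $U$ with $|U|\leq k$ a $p$-ary operation in $L$ that is cyclic on $U$. Applying an operation $f$ to the $p$ cyclic shifts of an operation $g$ gives an operation that is cyclic on $U$ whenever $f$ or $g$ is. So one operation would be cyclic on all these sets, and hence on $X$.

Choose $T$ minimal, and then a minimal naked set $(S,\sim)$ in $Q_\lambda(T)$. By~\eqref{eq:fibre}, all elements of $S$ agree on every proper subset of $T$. Fix $\alpha\not\sim\beta$ in $S$.

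Call $x\in X$ \emph{sensitive} if two operations in $L$ of the same arity agree on $X\setminus\{x\}$ but have different indices. Let $I$ be the set of sensitive points. Clearly $I\subseteq T$.

\begin{lemma}\label{lem:sensitive}
There are binary $u_1,u_2\in L$, with indices $1$ and $2$, that agree on every $U\not\supseteq I$. Moreover, $I\neq T$.
\end{lemma}

\begin{proof}
Start with the two projections, which have this property for $\emptyset$ in place of $I$. Suppose that $u_1,u_2$ have it for $I_0$, and let $x$ be sensitive. By identifying variables we find binary $v_1,v_2\in L$, with indices $1$ and $2$, that agree on $X\setminus\{x\}$. Then $u_1(v_1,v_2)$ and $u_2(v_1,v_2)$ have indices $1$ and $2$. They agree on every $U\not\supseteq I_0$. By idempotence they also agree on every $U$ omitting $x$. This proves the first statement by induction.

Suppose that $I=T$. Apply $u_1$ if the arguments restrict to $(\alpha,\beta)$ on $T$, and $u_2$ otherwise. This defines an operation in $L$: on supersets of $T$ the choice is visible, and on the other sets it is irrelevant. It sends both $(\alpha,\beta)$ and $(\beta,\alpha)$ to the class of $\alpha$, which is impossible.
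\end{proof}

Thus all elements of $S$ have the same restriction $\tau$ to $I$. The next lemma lets us prescribe values on $T$ while changing nothing on sets that do not contain $I$.

\begin{lemma}\label{lem:words}
There is a map $\kappa\colon\{\alpha,\beta\}\to S$, with $\kappa(x)\sim x$, such that the following holds for every $n$. There are $(n+2)$-ary $w_1,\dots,w_n\in L$ that agree on every $U\not\supseteq I$ and satisfy, on $T$,
\[w_j(\alpha,\beta,x_1,\dots,x_n)=\kappa(x_j)\qquad\text{for all }x_1,\dots,x_n\in\{\alpha,\beta\}.\]
\end{lemma}

\begin{proof}
The maps $u_1(\cdot,\alpha)$ and $u_1(\cdot,\beta)$ generate a finite monoid of transformations of $S$, each of which preserves both classes. Choose an idempotent $E$ of smallest image in this monoid. Write it as a term in $u_1$ with two parameter variables $a,b$, which stand for $\alpha,\beta$. For $x\in\{\alpha,\beta\}$, the map $E\circ u_1(\cdot,x)\circ E$ permutes the image of $E$. So for some $d\geq1$, the term
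\[G_x=(E\circ u_1(\cdot,x)\circ E)^d\]
induces $E$ for both values of $x$. Let $G'_x$ be the same term with one of the displayed factors $u_1(\cdot,x)$ replaced by $u_2(\cdot,x)$. Put
\[w_j(a,b,x_1,\dots,x_n)=G_{x_n}\circ\dots\circ G_{x_{j+1}}\circ G'_{x_j}\circ G_{x_{j-1}}\circ\dots\circ G_{x_1}\circ E\,(a).\]
On sets $U\not\supseteq I$, the operations $u_1$ and $u_2$ agree, and hence so do all $w_j$. On $T$, the value at $(\alpha,\beta,\bar x)$ is $\kappa(x_j)$, where $\kappa(x)=G'_x(E(\alpha))$. We have $\kappa(x)\sim x$ because $u_2$ has index $2$.
\end{proof}

Put $S_0=\{\kappa(\alpha),\kappa(\beta)\}$. An \emph{$I$-operation} is a partial operation $b$ on $Q_\lambda(X)$, defined when all arguments restrict to $\tau$ on $I$, such that
\begin{itemize}
\item $b$ preserves constraints;
\item for $U\supseteq I$, the restriction of the value to $U$ depends only on the restrictions of the arguments to $U$;
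\item for any $U$, if the arguments agree on $U$, then the value agrees with them on $U$.
\end{itemize}

\begin{lemma}\label{lem:index}
Every $n$-ary $I$-operation $b$ has an \emph{index} $i\in[n]$ such that, on $T$, we have $b(\bar x)\in S$ and $b(\bar x)\sim x_i$ for all $\bar x\in S_0^n$. Two $I$-operations that agree on $X\setminus\{z\}$, for some $z\notin I$, have the same index.
\end{lemma}

\begin{proof}
Define an $(n+2)$-ary operation $h$ on $Q_\lambda(X)$. If all $w_j(\bar y)$ restrict to $\tau$ on $I$, put $h(\bar y)=b(w_1(\bar y),\dots,w_n(\bar y))$. Otherwise put $h(\bar y)=w_1(\bar y)$. On every $U\not\supseteq I$, the $w_j$ agree, so $h$ agrees with $w_1$. On every $U\supseteq I$, both the case distinction and the value depend only on $\bar y|_U$. Hence $h$ is local. It is also idempotent and preserves constraints, so $h\in L$.

On $T$ we have
\[h(\alpha,\beta,x_1,\dots,x_n)=b(\kappa(x_1),\dots,\kappa(x_n)).\]
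When all $x_j$ equal $x$, this value is $\kappa(x)$. So the index of $h$ is one of its last $n$ positions, and this position gives the index of $b$.

If $b$ and $b'$ agree on $X\setminus\{z\}$, then so do the corresponding operations $h$ and $h'$. These have the same index because $z$ is not sensitive.
\end{proof}

\subsection{The index of a solution}

For each $n$, identify $I$ with a diagonal subset of $P_n$ of type $\tau$. Fix a finite $W'\subseteq P_n$ that contains a copy over $I$ of every input $(X;\bar z)$, where $\bar z$ is in the domain of the $n$-ary $I$-operations. If an idempotent solution is $I$-canonical on a copy of $W'$ over $I$, then reading off its values defines an $I$-operation. That copy therefore has an index.

\begin{lemma}\label{lem:uip}
There is a finite $W^*=W^*_n\supseteq W'$ such that any two copies of $W^*$ over $I$ on which an idempotent solution $s$ is $I$-canonical have the same index.
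\end{lemma}

\begin{proof}
Choose $W^*$ by Lemma~\ref{lem:ramsey}, for $W'$ and the number of colours needed below. Let $\varphi,\varphi'$ be the embeddings onto the two copies. Apply Lemma~\ref{lem:slideP} with $J=I$, and pull $s$ back along the hybrids. This gives idempotent solutions $s_{t,Y}$ on $W^*$. Colour each $U$ by the family $(s_{t,Y}|_U)$, for $t<m$ and $Y\subseteq U\setminus I$. The number of colours depends only on $|W'|$. Choose a copy of $W'$ on which this colouring is $I$-canonical.

We can now read off $I$-operations $b_{t,Y}$ for $t<m$ and $Y\subseteq X\setminus I$. The operations $b_{t,Y}$ and $b_{t,Y\cup\{z\}}$ agree on $X\setminus\{z\}$, and $b_{t,X\setminus I}=b_{t+1,\emptyset}$. By Lemma~\ref{lem:index} they all have the same index. The first and the last are the operations given by the two copies.
\end{proof}

So every idempotent solution $s$ has a well-defined index $\iota(s)$. It is locally constant among idempotent solutions, because it can be read off from one finite canonical copy. For an arbitrary solution $s$, choose $\delta\in\Gamma$ with $\delta s$ idempotent, by Proposition~\ref{prop:exist}, and put $\iota(s)=\iota(\delta s)$.

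\begin{lemma}\label{lem:iota}
The index $\iota(s)$ does not depend on $\delta$. It depends only on the restriction of $s$ to a fixed finite set. The two ends of any $I$-path of solutions have the same index.
\end{lemma}

\begin{proof}
If $\delta s$ and $\delta's$ are idempotent, then $\delta'\delta^{-1}$ fixes the diagonal. Choose a copy of $W^*$ on which both solutions are $I$-canonical. Their indices are read off on copies of $T$ with input in $S_0^n$. All proper subsets of such a copy are diagonal, and $\delta s$ agrees with the input on them. By Proposition~\ref{prop:unique}, the two solutions have the same value on the copy. This proves the first statement.

Suppose that $s_r\to s$ and that each $\delta_rs_r$ is idempotent. Along a subsequence $\delta_r\to\delta$, so $\delta_rs_r\to\delta s$, and $\delta s$ is idempotent. Hence $\iota(s_r)=\iota(s)$ eventually along this subsequence. It follows that $\iota$ is continuous. Compactness gives the second statement.

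For the third, by the path principle it suffices to consider solutions $s,s'$ that agree on all sets omitting some $w\notin I$. If $\delta s$ is idempotent, then $\delta s'$ is idempotent off $\{w\}$. By Proposition~\ref{prop:exist}, $\eta\delta s'$ is idempotent for some $\eta\in\Gamma_{\{w\}}$. This solution agrees with $\delta s$ away from $w$. Reading off the index on a copy of $W^*$ that avoids $w$ gives $\iota(s)=\iota(s')$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:L}}

We may restrict attention to polymorphisms with $f(a,\dots,a)=a$ for all $a\in C$. Indeed, $C$ is a maximal tuple, so every polymorphism can be brought into this form by composing it with an endomorphism. We can choose that endomorphism to depend only on the values $f(a,\dots,a)$, $a\in C$. This operation commutes with minors and is uniformly continuous.

Fix a realisation $\gamma\colon I\to B$ of $\tau$. Let $f$ be $n$-ary and let $\pi\colon[n]\to[r]$. A \emph{$\pi$-placement} is a tuple $\bar\varphi$ of maps $\varphi_i\colon P_r\to B$, $i\in[n]$, such that $\varphi_i$ realises $y_{\pi(i)}$ over $C$ and extends $\gamma$. Placements exist by homogeneity. Consider the map
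\[v\mapsto ef(\varphi_1(v),\dots,\varphi_n(v))\qquad(v\in P_r).\]
It is injective by (Q1) and Lemma~\ref{lem:neq}. It avoids $C$ by (Q1) and~\eqref{eq:max}, because the inputs agree on singletons. Its values therefore lie in $\bigcup\Theta_\infty$. Applying $\varepsilon$ to its type over $C$ gives a solution $s(f,\bar\varphi)$ on $P_r$.

\emph{The index of $s(f,\bar\varphi)$ does not depend on the $\pi$-placement.} Let $\bar\varphi'$ be another one. For finite $W\supseteq I$, slide each $\varphi_i|_W$ to $\varphi'_i|_W$ in $\sB$, keeping $\gamma(I)\cup C$ fixed. For each $t$ and $Y$, the $n$ hybrids define a solution on $W$ in the way just described. Let $W$ exhaust $P_r$ and take limits as in Lemma~\ref{lem:path}. We obtain an $I$-path from $s(f,\bar\varphi)$ to $s(f,\bar\varphi')$, and Lemma~\ref{lem:iota} applies.

Denote this index by $\xi(f,\pi)$, and put $\xi(f)=\xi(f,\mathrm{id})$. By Lemma~\ref{lem:iota}, computed with one fixed placement, $\xi$ is uniformly continuous. It remains to show that
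\[\xi(f^\pi)=\xi(f,\pi)=\pi(\xi(f)).\]

For the first equality, take an $\mathrm{id}$-placement $\bar\psi$ of $P_r$. Then $\varphi_i=\psi_{\pi(i)}$ is a $\pi$-placement, and $s(f,\bar\varphi)=s(f^\pi,\bar\psi)$.

For the second, take an $\mathrm{id}$-placement $\bar\psi$ of $P_n$, put $s=s(f,\bar\psi)$, and choose $\delta$ with $\delta s$ idempotent. Regard $P_r$ as an $n$-input, with the types $y_{\pi(1)},\dots,y_{\pi(n)}$. Choose a finite subset of $P_n$ on which $\delta s$ is $I$-canonical and which contains copies over $I$ of both $W^*_n$ and $W_r^*$. Let $b$ be the $I$-operation that it defines; its index is $\xi(f)$. Extend the embedding of $W^*_r$ to an embedding $j\colon P_r\to P_n$.

Then $\bar\psi\circ j$ is a $\pi$-placement, and $s(f,\bar\psi\circ j)=j^*s$. The pull-back of $\delta$ makes this solution idempotent. The corrected solution $j^*(\delta s)$ is $I$-canonical on $W_r^*$, where it defines the $I$-operation $b^\pi$. Its index is therefore $\pi(\xi(f))$. This proves Proposition~\ref{prop:L}, and with it Theorem~\ref{thm:main}. \qed

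\section{Free Amalgamation and Guarded Monotone SNP}\label{sec:apps}

A structure is \emph{irreducible} if any two distinct elements occur together in a tuple of some relation.

\subsection{Proof of Theorem~\ref{thm:free}}

Let $\cK$ be a free amalgamation class. It has strong amalgamation, and a finite structure belongs to $\cK$ if and only if all its irreducible substructures do. The class $\cK^<$ is Ramsey by the Ne\v set\v ril--R\"odl theorem~\cite{NR}. By Theorem~\ref{thm:main}, it remains to show that $\cK$ slides. We take $m=4$.

Given $V,J,\varphi,\varphi'$, let $V_0$ be the substructure of $\sB$ on $\varphi(V)\cup\varphi'(V)$. Add three new copies of $V\setminus J$. Together with $\varphi$ and $\varphi'$, they define $\varphi_0,\dots,\varphi_4$; call $\varphi_t(V\setminus J)$ \emph{layer $t$}. Add all images of tuples of $V$ under hybrids to the relations, and call the result $Z$.

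A tuple of $Z$ that contains a new point lies within two consecutive layers and $\varphi(J)$. It is the image of a tuple of $V$, and it contains at most one copy of each element of $V$. It follows that $V_0$ is a substructure of $Z$, and that all hybrids are embeddings. It also follows that every irreducible substructure of $Z$ lies in $V_0$ or in the range of a hybrid. So $Z\in\cK$, and embedding $Z$ into $\sB$ over $V_0$ finishes the proof. \qed

\subsection{Classes with forbidden homomorphisms}

Let $\cF$ be a finite set of finite connected structures in a finite signature $\sigma$, each containing at least one tuple. A structure is \emph{$\cF$-free} if no member of $\cF$ maps to it homomorphically. We use a version of the construction of~\cite{CSS,HN}, and include the verifications for this version.

Let $N_0$ bound the arities in $\sigma$ and the sizes of the members of $\cF$. Let $M$ bound the number of tuples in a $\sigma$-structure with $N_0$ elements. A \emph{piece} is a connected $\sigma$-structure with at most $N_0$ elements and a non-empty tuple of distinct \emph{roots}. For a $\sigma$-structure $G$, let $G^+$ have one relation for each piece, up to isomorphism. It consists of the images of the roots under the homomorphisms from the piece to $G$. The relations of $G$ are among these. Let $\cK_\cF$ be the class of substructures of $G^+$, for finite $\cF$-free $G$.

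\begin{proposition}\label{prop:forb}
The class $\cK_\cF$ satisfies the assumptions of Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
Call a tuple in the relation of a piece a \emph{fact}. For a structure $V$ in the new signature, let $G(V)$ be the $\sigma$-structure obtained from the set $V$ by attaching, for every fact, a fresh copy of its piece along the roots. If $V$ is a substructure of $G^+$, then $G(V)$ maps to $G$ fixing $V$. Hence $V\in\cK_\cF$ if and only if $G(V)$ is $\cF$-free and $G(V)^+$ has no new facts on $V$.

\emph{Finite boundedness.} A violation of this criterion is a homomorphism from a structure with at most $M$ tuples, so it uses at most $M$ attached copies. It already occurs in a substructure of $V$ with at most $n_0=(M+1)N_0$ elements.

\emph{Strong amalgamation.} Let $V_1,V_2\in\cK_\cF$ intersect in a common substructure $V_0$, and let $G$ be the union of $G(V_1)$ and $G(V_2)$ over the set $V_0$. Take a homomorphism to $G$ from a connected structure $H$ with at most $N_0$ elements, and suppose that its range meets $G(V_1)$. Consider a connected component of the part of $H$ mapped outside $G(V_1)$. Together with the tuples meeting it, it forms a piece whose roots are mapped into $V_0$. The corresponding fact holds in $V_2$, hence in $V_0$, and hence in $V_1$. So each such component can be redirected into $G(V_1)$. The same holds with $V_1$ and $V_2$ exchanged. Thus $G$ is $\cF$-free, and $G^+$ induces $V_1$ and $V_2$.

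\emph{The Ramsey property.} A \emph{completion} of a structure $D$ is an irreducible structure together with a homomorphism from $D$ that is an embedding on irreducible substructures. We use the following theorem of Hubi\v cka and Ne\v set\v ril~\cite[Section~2.1]{HN}. Let $\mathcal R$ be a Ramsey class of finite irreducible structures, and let $\mathcal C\subseteq\mathcal R$ be hereditary with strong amalgamation. Suppose that for each $D_0\in\mathcal R$ there is $n$ such that a finite structure $D$ has a completion in $\mathcal C$ whenever
\begin{itemize}
\item $D_0$ is a completion of $D$,
\item all irreducible substructures of $D$ are in $\mathcal C$, and
\item all substructures of $D$ with at most $n$ elements have completions in $\mathcal C$.
\end{itemize}
Then $\mathcal C$ is Ramsey.

Let $\mathcal R$ be the class of all finite linearly ordered structures, which is Ramsey by~\cite{NR}. Take $\mathcal C=\cK_\cF^<$ and $n=n_0$. For $D$ as above, the relation $<$ is acyclic; extend it to a linear order. A homomorphism from a member of $\cF$ to $G(D)$, or a new fact on an irreducible substructure of $D$, would arise already in a substructure of size at most $n_0$. It would carry over to a completion of that substructure in $\mathcal C$, which is impossible. So $G(D)^+$, restricted to $D$ and given the extended order, is a completion in $\mathcal C$.

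\emph{Sliding.} Put $m=M+2$. Given $V,J,\varphi,\varphi'$, let $V_0$ be the substructure on $\varphi(V)\cup\varphi'(V)$. Add $m-1$ new copies of $V\setminus J$ to $G(V_0)$, thereby defining $\varphi_0,\dots,\varphi_m$. For every fact of $V$ and every hybrid $\varphi_{t,Y}$, attach a copy of the piece to the image of the fact. Call the copies attached for a given $t$ the \emph{$t$th slab}, and let $G$ be the resulting structure.

If the slab $t_1$ is deleted, what remains retracts onto $G(V_0)$. To see this, send $\varphi_t(v)$ to $\varphi(v)$ for $t\leq t_1$ and to $\varphi'(v)$ for $t>t_1$. Then send the remaining attached copies to the corresponding copies in $G(V_0)$.

A homomorphism to $G$ from a piece, or from a member of $\cF$, uses at most $M$ slabs. So it avoids a slab other than any prescribed one, and we can compose it with the corresponding retraction. This shows that $G$ is $\cF$-free and has no new facts on $V_0$. For a fact on the range of $\varphi_{t,Y}$, choose $t_1\neq t$. The retraction turns $\varphi_{t,Y}$ into $\varphi$ or $\varphi'$, so the fact holds in $V$. Thus all hybrids are embeddings into $G^+$. Finally, embed $G^+$ into the limit of $\cK_\cF$ over $V_0$.
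\end{proof}

\subsection{Proof of Theorem~\ref{thm:gmsnp}}\label{sec:gmsnp}

We follow the definition in~\cite{BPR}. A GMSNP sentence has the form
\[\exists X_1\dots\exists X_r\ \forall\bar x\ \bigwedge_i\neg\phi_i.\]
Each \emph{pattern} $\phi_i$ is a conjunction of input atoms, equalities, atoms $X_j(\bar y)$ and negated atoms $\neg X_j(\bar y)$. The variables of each negated atom must occur together in an unnegated relational atom of the same pattern. We eliminate equalities by identifying variables.

Suppose first that all patterns are connected. As in~\cite{BKS}, we express the problem as a CSP. Add a symbol $\overline X_j$ for each $X_j$. Let $\cF$ consist of the patterns, viewed as structures with $\overline X_j$ in place of $\neg X_j$, and of the structures $X_j(\bar y)\wedge\overline X_j(\bar y)$. Let $\sB$ be the limit of $\cK_\cF$. For each input symbol $R$, let $R^\sA$ consist of the tuples $\bar a\in R^\sB$ such that, for each $j$, every tuple of entries of $\bar a$ of the appropriate length lies in $X_j$ or in $\overline X_j$. Then $\sA$ is a first-order reduct of $\sB$.

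We claim that an input structure $G$ satisfies the sentence if and only if it maps homomorphically to $\sA$. Call a tuple \emph{covered} if its entries occur together in an input tuple of $G$. Suppose that $G$ satisfies the sentence. By guardedness, the witnesses $X_j$ may be restricted to covered tuples. Let $\overline X_j$ consist of the other covered tuples of the same length. This expansion of $G$ is $\cF$-free, so it maps to $\sB$, and hence $G$ maps to $\sA$. Conversely, given a homomorphism to $\sA$, let $X_j$ consist of the covered tuples that are mapped into $X_j^\sB$. In an occurrence of a pattern, the tuples of the negated atoms would be covered, and so would be mapped into the relations $\overline X_j^\sB$. This is impossible, since $\sB$ is $\cF$-free. By Proposition~\ref{prop:forb} and Theorem~\ref{thm:main}, the problem is in P or NP-complete.

The general case follows by a standard argument. Forbidding a disconnected pattern amounts to forbidding one of its components. So the problem is a finite union of problems $\CSP(\sA_1),\dots,\CSP(\sA_q)$ as above, and we may assume that none of them is contained in another. If all are in P, so is their union. Otherwise, say that $\CSP(\sA_1)$ is NP-complete. For each $i\neq1$, choose a structure that maps to $\sA_1$ but not to $\sA_i$, and let $G_0$ be the disjoint union of these structures. Then $G\mapsto G\sqcup G_0$ reduces $\CSP(\sA_1)$ to the union, which is therefore NP-complete. \qed

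\end{document}
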